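\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[text={156mm,246mm},centering]{geometry}
\numberwithin{equation}{subsection}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem*{remarks*}{Remarks}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_{\ell}}

\title{Betti number bounds for affine varieties, one degree at a time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
From Artin's vanishing theorem and the Euler characteristic of a smooth
complete intersection, we derive in one short argument both Betti number
bounds of Wan and Zhang for affine varieties in arbitrary characteristic.
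The argument uses no exponential sums, perverse sheaves or $p$-adic
estimates. It also improves both bounds: if $V\subset\A^n$ has codimension
$s\geq1$ and is defined by $r$ polynomials of degree at most $d$, then its
compactly supported Betti numbers add up to at most
$d^n\sum_{j=s}^r\binom{n-1}{j-1}$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the size of the compactly supported cohomology of an
affine variety, in terms of the number and the degrees of its equations.
Wan and Zhang \cite{WZ25} proved two bounds of this kind. The first holds
for all varieties and has the right order of growth in the degree. The
second holds for complete intersections and is asymptotically optimal.

They obtain the second bound by specialization and a weak Lefschetz theorem.
The first comes out of a much longer study of toric exponential sums. We show
that both are cases of a single inequality, which has a short direct proof.
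The precise statements follow.

\subsection{Compactly supported Betti numbers of affine varieties}

Throughout, $k$ is an algebraically closed field, $\ell$ is a prime
invertible in $k$, and $n,r,d$ are positive integers. For a variety $V$ over
$k$ put
\[
B_c(V,\ell)=\sum_i\dim\HH^i_c(V;\Ql).
\]

\begin{theorem}[See \S\ref{sec:proofs}]\label{thm:main}
Let $V\subset\A^n_k$ be the zero locus of $r$ polynomials of degree at most
$d$. Suppose that $\dim V\leq n-s$, where $s\geq1$. Then
\[
B_c(V,\ell)\leq d^n\sum_{j=s}^{r}\binom{n-1}{j-1}.
\]
The same bound holds with coefficients in $\mathbb{F}_\ell$.
\end{theorem}

As in \cite{WZ25}, write $B_c(n,r;d)$ for the supremum of $B_c(V,\ell)$ over
all $k$, all $\ell$, and all $V\subset\A^n_k$ defined by $r$ polynomials of
degree at most $d$.

\begin{corollary}[See \S\ref{sec:proofs}]\label{cor:general}
For all $n,r,d$,
\[
(d-1)^n\leq B_c(n,r;d)\leq\binom{n+r-2}{r-1}d^n .
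\]
Moreover, $B_c(n,r;d)\leq 2^{n-1}d^n$ for every $r$.
\end{corollary}

Katz \cite{Kat01} proved $B_c(n,r;d)\leq 6\cdot2^r(rd+3)^{n+1}$. Wan and Zhang
\cite[\S1.1]{WZ25} lowered the exponent to $n$, by proving
\begin{equation}\label{eq:wz1}\tag{WZ1}
(d-1)^n\leq B_c(n,r;d)\leq 3^r\binom{n+r-1}{r-1}(2d+1)^n .
\end{equation}
Corollary~\ref{cor:general} implies \eqref{eq:wz1}.

The proof of \eqref{eq:wz1} in \cite{WZ25} converts $V$ into an exponential
sum in $n+r$ variables and decomposes $\A^{n+r}$ into tori. It then uses a
generic vanishing theorem for Artin--Schreier sheaves, an estimate of Swan
conductors, and Khovanskii's formula, which is reached by lifting to
characteristic zero. A second argument there, based on the $p$-adic estimate
of Adolphson and Sperber \cite{AS87}, gives the order $d^n$ but in general not
the constant in \eqref{eq:wz1}. None of these tools is needed below.

\subsection{Compactly supported Betti numbers of affine complete intersections}

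For $r\leq n$, let $B_c^{\mathrm{ci}}(n,r;d)$ be the same supremum, restricted
to those $V$ that have dimension $n-r$. The upper bound in the next statement
is the case $s=r$ of Theorem~\ref{thm:main}.

\begin{corollary}[See \S\ref{sec:proofs}]\label{cor:ci}
For $r\leq n$,
\[
\binom{n-1}{r-1}(d-1)^n\leq B_c^{\mathrm{ci}}(n,r;d)\leq\binom{n-1}{r-1}d^n .
\]
\end{corollary}

The second theorem of Wan and Zhang \cite[\S1.2]{WZ25} is this statement with
$(d+1)^n$ in place of $d^n$.

\begin{remarks*}
\begin{enumerate}[wide,label=(\alph*)]
\item Specialization controls $\HH_c^{n-r}(V)$, and the weak Lefschetz theorem
controls $\HH^i_c(V)$ for $i>\dim V$. The remaining degrees are the obstacle
that leads Wan and Zhang to exponential sums \cite[\S1.2]{WZ25}. Pan, Zhang
and Zhang \cite{PZZ26} meet the same obstacle for hypersurfaces in a singular
variety, and treat it with perverse d\'evissage and characteristic classes.

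Our observation is that \emph{the equations may be chosen anew for each
cohomological degree}. To bound $\HH^i_c(V)$, we enlarge $V$ to the zero locus
$X$ of $n-i$ general linear combinations of its equations. Then
$\dim(X\setminus V)\leq i$. In the exact sequence
\[
\HH^i_c(X)\longrightarrow\HH^i_c(V)\longrightarrow\HH^{i+1}_c(X\setminus V),
\]
specialization applies to the left term and the weak Lefschetz theorem applies
to the right term.

\item Apart from this step, the ingredients are known, and we reprove them in
the simple forms that we need. The plan of specializing, slicing and computing
the generic case is that of \cite{WZ25}. For complete intersections our proof
is a streamlined version of theirs, without vanishing cycles or the hard
Lefschetz theorem. Lemma~\ref{lem:artin} is standard.
Lemma~\ref{lem:lefschetz} is a form of the weak Lefschetz theorems of
Skorobogatov \cite{Sko92} and Deligne \cite[Appendix]{Kat93}; compare
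\cite[Lemmas~3.2 and~3.8]{WZ23}. Lemma~\ref{lem:special} is a case of the
semicontinuity theorem of Katz \cite{Kat03} and Wan--Zhang
\cite[Lemma~3.1]{WZ25}; see also \cite[\S2]{Zha26}. Cutting by general linear
combinations goes back to Kronecker (see \cite{Per42}). It is used in
\cite{WZ25} with $n+1$ combinations and with $\operatorname{codim}V$
combinations.

\item Wan and Zhang ask whether $B_c(n,r;d)\sim\binom{n-1}{r-1}d^n$ as
$d\to\infty$ when $r\leq(n+1)/2$. We do not settle this, but
Proposition~\ref{prop:key} and Theorem~\ref{thm:main} give the analogue for
each single degree. For $1\leq j\leq n$ and any number of equations,
\[
\dim\HH_c^{n-j}(V;\Ql)\leq\binom{n-1}{j-1}d^n+O_n(d^{n-1}),
\]
and generic complete intersections of codimension $j$ attain the leading term.
The results of \cite{WZ25} on exponential sums and Newton polygons are not
treated here.
\end{enumerate}
\end{remarks*}

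\subsection*{Organization}
Section~\ref{sec:prelim} lists the facts that we quote and draws two
consequences of Artin's theorem. Section~\ref{sec:special} compares the lowest
Betti number of a zero locus with that of a generic one, which is computed in
\S\ref{sec:generic}. Section~\ref{sec:bounds} contains the new step and the
proofs of the results above.

\section{Notation, conventions, and vanishing theorems}\label{sec:prelim}

Varieties need not be irreducible or reduced, and $\dim\emptyset=-\infty$.
Unless otherwise stated, coefficients are in $\Lambda=\mathbb{F}_\ell$. Tate
twists are omitted. Put
\[
b_i(X)=\dim\HH^i_c(X;\Lambda),\qquad \chi(X)=\sum_i(-1)^ib_i(X).
\]
These numbers do not change when $k$ is replaced by an algebraically closed
extension. By the universal coefficient theorem,
$\dim\HH^i_c(X;\Ql)\leq b_i(X)$, and $\chi(X)$ is also the Euler characteristic
with $\Ql$-coefficients. So it suffices to prove upper bounds for the $b_i$.

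A collection of polynomials of degree $d$ with coefficients in an algebraically
closed extension $k'$ of $k$ is \emph{generic over $k$} if all its coefficients
are algebraically independent over $k$. We use the same term for a hyperplane
with a generic equation. Intersections with generic objects are formed
over~$k'$.

\subsection{Standard facts}
We use Bertini's theorem, the constructibility of $R\pi_!$ and its
compatibility with base change, and the excision sequence. For $Z$ closed in
$X$, the last of these gives
\begin{equation}\label{eq:excision}
b_i(Z)\leq b_i(X)+b_{i+1}(X\setminus Z),\qquad
b_i(X\setminus Z)\leq b_i(X)+b_{i-1}(Z).
\end{equation}
The only other inputs are the following.
\begin{itemize}
\item[(A)] If $U$ is affine of dimension at most $m$ and $\mathcal F$ is a
constructible sheaf, then $\HH^i(U;\mathcal F)=0$ for $i>m$
\cite[XIV, 3.2]{SGA4}.
\item[(D)] If $p$ is smooth of relative dimension $e$, then
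$p^!\simeq p^*[2e]$ (Poincar\'e duality) \cite[XVIII, 3.2.5]{SGA4}.
\item[(G)] If $u$ is a morphism of varieties over a variety $S$ and
$\mathcal F$ is constructible, then over some dense open subset of $S$ the
formation of $Ru_*\mathcal F$ commutes with every base change
\cite[Th.~finitude, 1.9]{SGA4h}.
\item[(E)] If $Z$ is smooth and projective of pure dimension $m$, then
$\chi(Z)=\deg c_m(T_Z)$ \cite[VII, 4.9]{SGA5}.
\end{itemize}

\begin{lemma}\label{lem:artin}
Let $U$ be smooth and affine of pure dimension $n$, and let $X\subset U$ be the
zero locus of $j\geq0$ regular functions. Then $b_i(X)=0$ for $i<n-j$.
\end{lemma}

\begin{proof}
The case $j=0$ follows from (A) and (D). For $j>0$, let $X'$ be the zero locus
of the first $j-1$ functions, and let $f$ be the last function. Then
$X'\setminus X$ is cut out by $j-1$ functions in the smooth affine variety
$U[1/f]$. By induction, $b_i(X)\leq b_i(X')+b_{i+1}(X'\setminus X)=0$ for
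$i<n-j$.
\end{proof}

\subsection{A weak Lefschetz theorem}

\begin{lemma}\label{lem:lefschetz}
Let $X\subset\PP^N_k$ be locally closed of dimension at most $m$, and let $H$
be a hyperplane generic over $k$. Then $\dim(X\cap H)\leq m-1$, and
\[
b_i(X)\leq b_{i-2}(X\cap H)\quad\text{for } i>m,
\]
with equality for $i>m+1$.
\end{lemma}

\begin{proof}
The hyperplane $H$ contains no $k$-point, hence no component of $X$. This gives
the first assertion.

Let $\mathcal F$ be the extension by zero of $\Lambda_X$ to $\PP^N$. Let
$\iota\colon I\to\PP^N\times\check\PP^N$ be the universal hyperplane, and let
$p$ be the projection of the product to $\PP^N$. The maps $p$ and $p\iota$ are
smooth of relative dimensions $N$ and $N-1$. Applying (D) to both sides of
$\iota^!p^!=(p\iota)^!$ gives
\[
\iota^!p^*\mathcal F\simeq\iota^*p^*\mathcal F[-2].
\]
The point $H$ lies over the generic point of $\check\PP^N$. By (G), applied to
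the inclusion of the complement of $I$, the formation of
$\iota^!p^*\mathcal F$ commutes with passage to the fiber over this point.
Hence, over $k'$, the cohomology of $\mathcal F$ with supports in $H$ is
$\HH^{*-2}(H;\mathcal F)=\HH_c^{*-2}(X\cap H)$, and there is an exact sequence
\[
\HH^{i-1}(\PP^N\setminus H;\mathcal F)\to\HH^{i-2}_c(X\cap H)\to\HH^i_c(X)
\to\HH^i(\PP^N\setminus H;\mathcal F).
\]
On $\PP^N\setminus H$ the sheaf $\mathcal F$ is supported on the affine variety
$\overline X\setminus H$, which has dimension at most $m$. By (A), the last
term vanishes for $i>m$, and the first vanishes for $i>m+1$.
\end{proof}

\section{Specialization of Betti numbers}\label{sec:special}
\numberwithin{equation}{section}

Fix $d$. For $1\leq j\leq n$, a \emph{generic complete intersection of type
$(n,j)$} is the zero locus in $\A^n_{k'}$ of a collection of $j$ polynomials of
degree $d$ that is generic over $k$. The next lemma makes no assumption on the
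dimension of $X$.

\begin{lemma}\label{lem:special}
Let $1\leq j\leq n$, and let $X\subset\A^n_k$ be the zero locus of polynomials
$g_1,\dots,g_j$ of degree at most $d$. Then $b_{n-j}(X)\leq b_{n-j}(Y)$ for
some generic complete intersection $Y$ of type $(n,j)$.
\end{lemma}

\begin{proof}
Put $m=n-j$. Choose $g'_1,\dots,g'_j$ of degree $d$ and generic over $k$, and
work over $k'$. Consider
\[
\pi\colon\mathcal X=\{g_1+tg_1'=\dots=g_j+tg_j'=0\}\subset\A^{n}\times\A^1
\longrightarrow\A^1,\qquad (x,t)\mapsto t .
\]
The fiber at $0$ is $X$. The fiber at any $t\in k^\times$ is a generic complete
intersection.

Lemma~\ref{lem:artin}, applied to the fibers, gives $R^q\pi_!\Lambda=0$ for
$q<m$. Applied to $\mathcal X\subset\A^{n+1}$, it gives
$\HH^m_c(\mathcal X)=0$. So, for $\mathcal G=R^m\pi_!\Lambda$, the Leray
spectral sequence yields
\[
\HH^0_c(\A^1;\mathcal G)=\HH^m_c(\mathcal X)=0 .
\]
Thus $\mathcal G$ has no nonzero section with finite support.

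Let $u\colon U\to\A^1$ be a dense open subset on which $\mathcal G$ is locally
constant. The kernel of $\mathcal G\to u_*u^*\mathcal G$ has finite support, so
it is zero. Therefore $\mathcal G_0=\HH^m_c(X)$ embeds in the inertia
invariants at $0$ of $u^*\mathcal G$, and $b_m(X)$ is at most the rank of
$u^*\mathcal G$. This rank is $b_m(\pi^{-1}(t))$ for any $t\in k^\times\cap U$,
and such a $t$ exists because $k$ is infinite.
\end{proof}

\section{Betti numbers of generic complete intersections}\label{sec:generic}

Write $[h^n]$ for the coefficient of $h^n$ in a power series, and put
$w=dh/(1-dh)$. For $n,j\geq0$ define
\[
\nu(n,j)=[h^n]\bigl((1-h)^nw^j\bigr)-(-1)^{n-j}.
\]
For $1\leq j\leq n$ define, with $0^0=1$,
\[
P(n,j)=\binom{n-1}{j-1}d^j(d-1)^{n-j},
\]
and put $P(n,j)=0$ for all other $j$.

\begin{lemma}\label{lem:generic}
Let $Y$ be a generic complete intersection of type $(n,j)$, and put $m=n-j$.
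Then $\dim Y=m$ and $\chi(Y)=1+(-1)^m\nu(n,j)$. If $m>0$, then
$b_m(Y)=\nu(n,j)$. If $m=0$, then $b_0(Y)=d^n$.
\end{lemma}

\begin{proof}
By Bertini's theorem, the homogenized equations define a smooth
$m$-dimensional $Z\subset\PP^n$, transverse to the hyperplane at infinity. Let
$Z'=Z\setminus Y$. By (E) and the adjunction formula,
\[
\chi(Y)=\chi(Z)-\chi(Z')
=[h^n]\,\bigl((1+h)^{n+1}-h(1+h)^n\bigr)\Bigl(\frac{dh}{1+dh}\Bigr)^j .
\]
The first factor is $(1+h)^n$. Replacing $h$ by $-h$ gives the formula for
$\chi(Y)$. If $m=0$, it reads $b_0(Y)=d^n$.

Let $m>0$. In the $d$-th Veronese embedding of $\A^n$, each equation of $Y$ is a
hyperplane, generic over the algebraically closed field generated by $k$ and
the coefficients of the preceding equations. So $j$ applications of
Lemma~\ref{lem:lefschetz} give $b_i(Y)=b_{i+2j}(\A^n)$ for $i>m$. This is $1$
for $i=2m$ and $0$ otherwise. By Lemma~\ref{lem:artin}, $b_i(Y)=0$ for $i<m$.
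Hence $\chi(Y)=1+(-1)^mb_m(Y)$.
\end{proof}

\begin{lemma}\label{lem:numbers}
For $1\leq j\leq n$,
\[
\nu(n,j)\geq\binom{n-1}{j-1}(d-1)^n
\qquad\text{and}\qquad
\nu(n,j)+\nu(n-1,j)=P(n,j).
\]
\end{lemma}

\begin{proof}
The identities $(1-h)w=h\,(d+(d-1)w)$ and $1=d-(d-1)$ give
\[
\nu(n,j)=d\,\nu(n-1,j-1)+(d-1)\,\nu(n-1,j)\qquad(n,j\geq1).
\]
Also $\nu(n,0)=0$, $\nu(n,n)=d^n-1$ and $\nu(n-1,n)=1$. So both assertions hold
for $j=n$, and they hold for $j=0$ if $\binom{n-1}{-1}$ is read as $0$. For
$0<j<n$ they follow by induction on $n$ from the recursion and Pascal's rule.
\end{proof}

\section{Bounds for arbitrary varieties}\label{sec:bounds}
\numberwithin{equation}{subsection}

\subsection{One degree at a time}

\begin{proposition}\label{prop:key}
Let $V\subset\A^n_k$ be the zero locus of polynomials $f_1,\dots,f_r$ of degree
at most $d$, and let $H\subset\A^n_{k'}$ be a hyperplane generic over $k$. For
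$1\leq j\leq n$ and $i=n-j$,
\[
b_i(V)\leq P(n,j)+b_{i-2}(V\cap H).
\]
\end{proposition}

\begin{proof}
We choose $k$-linear combinations $g_1,\dots,g_j$ of $f_1,\dots,f_r$ one after
another. Given $g_1,\dots,g_{a-1}$, pick a point on each irreducible component
of $\{g_1=\dots=g_{a-1}=0\}\setminus V$. These points lie outside $V$ and $k$
is infinite, so some combination $g_a$ vanishes at none of them. Each step
lowers the dimension outside $V$. Thus $X=\{g_1=\dots=g_j=0\}$ contains $V$,
and $W=X\setminus V$ has dimension at most $i$.

Suppose that $i\geq2$. Using \eqref{eq:excision}, then
Lemma~\ref{lem:lefschetz} for $W$, then \eqref{eq:excision} again, we get
\begin{align*}
b_i(V)&\leq b_i(X)+b_{i+1}(W)\\
&\leq b_i(X)+b_{i-1}(W\cap H)\\
&\leq b_i(X)+b_{i-1}(X\cap H)+b_{i-2}(V\cap H).
\end{align*}
Both $X\subset\A^n$ and $X\cap H\subset H\simeq\A^{n-1}$ are cut out by $j$
polynomials of degree at most $d$, and $j<n-1$. By Lemmas~\ref{lem:special},
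\ref{lem:generic} and~\ref{lem:numbers},
\[
b_i(X)+b_{i-1}(X\cap H)\leq\nu(n,j)+\nu(n-1,j)=P(n,j).
\]

Suppose that $i\leq1$, and let $\overline W$ be the closure of $W$ in $X$. Then
$\overline W\setminus W$ is empty if $i=0$ and finite if $i=1$. In both cases
$\HH^i_c(\overline W\setminus W)=0$, so the composite
$\HH_c^{i+1}(W)\to\HH_c^{i+1}(X)\to\HH_c^{i+1}(\overline W)$ is injective.
Hence $\HH^i_c(X)\to\HH^i_c(V)$ is surjective. By the same three lemmas,
$b_i(X)\leq d^n=P(n,j)$ if $i=0$, and $b_i(X)\leq\nu(n,j)\leq P(n,j)$ if $i=1$.
\end{proof}

\subsection{Proofs of \ref*{thm:main}, \ref*{cor:general} and \ref*{cor:ci}}
\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $H$ be a hyperplane generic over $k$. For $i<n-r$ we have $b_i(V)=0$ by
Lemma~\ref{lem:artin}. For $i>n-s$ we have $b_i(V)\leq b_{i-2}(V\cap H)$ by
Lemma~\ref{lem:lefschetz}. Proposition~\ref{prop:key} covers the other degrees
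$i\geq0$. Summing over $i$,
\[
\sum_ib_i(V)\leq\sum_{j=s}^rP(n,j)+\sum_ib_i(V\cap H).
\]
The variety $V\cap H\subset H\simeq\A^{n-1}_{k'}$ satisfies the hypotheses of
the theorem with the same $r$, $d$ and $s$. We can therefore iterate, and after
$n$ steps the section is empty because $s\geq1$. This gives
\[
\sum_ib_i(V)\leq\sum_{j=s}^r\sum_{m=j}^nP(m,j).
\]
Finally,
\[
\sum_{m=j}^nP(m,j)\leq\binom{n-1}{j-1}d^j\sum_{e=0}^{n-j}(d-1)^e
\leq\binom{n-1}{j-1}d^n .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ci}]
The upper bound is Theorem~\ref{thm:main} with $s=r$. For the lower bound, let
$Y$ be a generic complete intersection of type $(n,r)$. Its top cohomology
group $\HH_c^{2(n-r)}(Y;\Ql)$ is nonzero and lies in even degree. By
Lemmas~\ref{lem:generic} and~\ref{lem:numbers},
\[
B_c(Y,\ell)\geq|\chi(Y)-1|=\nu(n,r)\geq\binom{n-1}{r-1}(d-1)^n .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:general}]
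Repeating an equation shows that
$B_c(n,r;d)\geq B_c^{\mathrm{ci}}(n,1;d)\geq(d-1)^n$. For the upper bounds,
note that $B_c(\A^n,\ell)=1$, and that Theorem~\ref{thm:main} applies with
$s=1$ to every $V\neq\A^n$. The sum $\sum_{j=1}^r\binom{n-1}{j-1}$ is at most
$2^{n-1}$. By Vandermonde's identity it is also at most
\[
\sum_{j=1}^r\binom{n-1}{j-1}\binom{r-1}{r-j}=\binom{n+r-2}{r-1}.\qedhere
\]
\end{proof}

\begin{thebibliography}{SGA4$\frac12$}

\bibitem[AS87]{AS87}
A.~Adolphson and S.~Sperber, \emph{Newton polyhedra and the degree of the
$L$-function associated to an exponential sum}, Invent. Math. \textbf{88}
(1987), 555--569.

\bibitem[Kat93]{Kat93}
N.~M. Katz, \emph{Affine cohomological transforms, perversity, and monodromy},
J. Amer. Math. Soc. \textbf{6} (1993), 149--222.

\bibitem[Kat01]{Kat01}
N.~M. Katz, \emph{Sums of Betti numbers in arbitrary characteristic}, Finite
Fields Appl. \textbf{7} (2001), 29--44.

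\bibitem[Kat03]{Kat03}
N.~M. Katz, \emph{A semicontinuity result for monodromy under degeneration},
Forum Math. \textbf{15} (2003), 191--200.

\bibitem[Per42]{Per42}
O.~Perron, \emph{Beweis und Versch\"arfung eines Satzes von Kronecker}, Math.
Ann. \textbf{118} (1942), 441--448.

\bibitem[PZZ26]{PZZ26}
X.~Pan, D.~Zhang and X.~Zhang, \emph{Asymptotic Betti bounds for hypersurfaces
in a singular variety}, arXiv:2601.20179.

\bibitem[SGA4]{SGA4}
M.~Artin, A.~Grothendieck and J.-L. Verdier, \emph{Th\'eorie des topos et
cohomologie \'etale des sch\'emas, Tome 3}, Lecture Notes in Math. 305,
Springer, 1973.

\bibitem[SGA4$\frac12$]{SGA4h}
P.~Deligne, \emph{Cohomologie \'etale}, Lecture Notes in Math. 569, Springer,
1977.

\bibitem[SGA5]{SGA5}
A.~Grothendieck et al., \emph{Cohomologie $\ell$-adique et fonctions $L$},
Lecture Notes in Math. 589, Springer, 1977.

\bibitem[Sko92]{Sko92}
A.~N. Skorobogatov, \emph{Exponential sums, the geometry of hyperplane
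sections, and some Diophantine problems}, Israel J. Math. \textbf{80} (1992),
359--379.

\bibitem[WZ23]{WZ23}
D.~Wan and D.~Zhang, \emph{Hodge and Frobenius colevels of algebraic
varieties}, arXiv:2309.16290.

\bibitem[WZ25]{WZ25}
D.~Wan and D.~Zhang, \emph{Betti number bounds for varieties and exponential
sums}, arXiv:2501.12623.

\bibitem[Zha26]{Zha26}
D.~Zhang, \emph{Weil conjectures and affine hypersurfaces}, arXiv:2601.20187.

\end{thebibliography}

\end{document}
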